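\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\mathrm e}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Entire solutions and the analyticity radius]
{Failure of entire analyticity for every nonlinear Navier--Stokes flow
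on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine all real solutions of the unforced Navier--Stokes equations
on \(\T^2\) that are entire in space on a time interval.  After the mean
is removed, they are the shear flows and the flows with Fourier support on
one circle about the origin.  Every other solution has finite analyticity
radius at all positive times outside a set of logarithmic capacity zero.
Moreover, \(\rad(u(t))/t\) converges in measure to \(\sqrt\Lambda\) as
\(t\to\infty\), where \(\Lambda\) is the limiting ratio of enstrophy to
energy.  No smallness, symmetry, or genericity is assumed.

The proof sets two facts against each other.  A dimension count in jet
space produces a universal differential polynomial that vanishes on every
entire solution, whatever its growth.  Differential Galois theory, applied
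to the Foias--Saut expansion, shows that a periodic solution outside the two
families satisfies no polynomial differential equation beyond the
consequences of Navier--Stokes.
\end{abstract}
\maketitle

\section{Introduction}

Strong solutions of the Navier--Stokes equations are analytic in space at
positive times, and many works bound their analyticity radius from below;
see \cite{FT,GK,HS,CGZ,LZ,ALN}.  Such bounds show that the Fourier
coefficients decay at least exponentially.  They leave open whether the
decay is faster, as it is for the heat equation.  An exponential tail was
anticipated by von Neumann and is observed in computations; the history is
recalled in \cite{BFPRT}.

An upper bound for the radius is a lower bound for infinitely many Fourier
coefficients, and the Navier--Stokes interactions have no sign from which
such a bound could be read.  Upper bounds have therefore been sought in
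models.  Chen, Li, Nguyen, and Zhang \cite{CLNZ} obtained them for an
energy-canceling system that reduces to Burgers' equation and for a sparse
projection of the SQG equation.  They asked what governs the growth of the
radius for the true nonlinearity.

On \(\T^2\), the true nonlinearity has two classical families of entire
solutions.  If the initial frequencies lie on a line through the origin, or
on a circle centered there, then the transport term is a gradient and the
solution is a heat flow.  This leads to the following question.

\begin{quote}
Is there any other entire solution?  If there is none, how fast does the
analyticity radius of the remaining solutions grow?
\end{quote}

We answer both parts for every finite-energy solution on \(\T^2\):
\begin{enumerate}
\item There is no other entire solution.  As soon as the nonlinearity acts,
it creates complex singularities.
\item The singularities recede from the real torus at a definite speed,
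which is the wave number of the slowest mode present in the solution.
\end{enumerate}

\subsection*{Notation}

Let \(\T^2=(\R/2\pi\Z)^2\) and \(f=\sum_k\widehat f(k)e^{ik\cdot x}\).  The
analyticity radius of \(f\in L^2\) is
\begin{equation}\label{eq:radius}
 \rad(f)=\sup\Bigl\{\sigma\geq0:\sum_ke^{2\sigma\abs k}|\widehat f(k)|^2<\infty\Bigr\}
 =-\limsup_{\abs k\to\infty}\frac{\log|\widehat f(k)|}{\abs k}.
\end{equation}
We put \(k^\perp=(-k_2,k_1)\) and
\(J(f,g)=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g\).  On \(\CC^2\),
the product \(k\cdot k'\) is bilinear and \(\abs k\) is the Hermitian norm.
For a multi-index \(\alpha\), we write
\(\partial^\alpha=\partial_1^{\alpha_1}\partial_2^{\alpha_2}\partial_t^{\alpha_3}\).
A subset of \(\CC\) is \emph{polar} if it has logarithmic capacity zero.
Such a set has Hausdorff dimension zero.

\subsection*{Main results}

We consider
\begin{equation}\label{eq:NS}
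 \partial_tu+u\cdot\nabla u-\Delta u+\nabla\pi=0,\qquad
 \operatorname{div}u=0,\qquad u|_{t=0}=u^{\rm in},
\end{equation}
where \(u^{\rm in}\in L^2(\T^2)\) is real-valued, divergence free, and of
mean zero.  A Galilean transformation and a rescaling reduce any mean and
any positive viscosity to this case.  The solution is unique, global, and
smooth for \(t>0\).  Its mean-zero stream function, defined by
\(u=\nabla^\perp\psi\), satisfies
\begin{equation}\label{eq:stream}
 \Delta^2\psi-\partial_t\Delta\psi=J(\psi,\Delta\psi).
\end{equation}
We call \(u\) \emph{elementary} if the Fourier support of \(u^{\rm in}\) lies
on a line through the origin or on a circle centered at the origin.  In
that case \(u(t)=e^{t\Delta}u^{\rm in}\), and \(\rad(u(t))=\infty\) for all
\(t>0\).  For every \(u\ne0\), Foias and Saut \cite{FS84} showed that
\[
 \Lambda=\lim_{t\to\infty}\frac{\norm{\nabla u(t)}_{L^2}^2}{\norm{u(t)}_{L^2}^2}
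\]
exists and is an eigenvalue of \(-\Delta\).

\begin{theorem}\label{thm:main}
Let \(u\) be a solution of \eqref{eq:NS} that is not elementary.
\begin{enumerate}
\item[(a)] \(\rad(u(t))<\infty\) for all \(t>0\) outside a polar set.
\item[(b)] \(\liminf_{t\to\infty}\rad(u(t))/t=\sqrt\Lambda\), and for every
\(\varepsilon>0\),
\begin{equation}\label{eq:in-measure}
 \lim_{T\to\infty}
 \abs{\bigl\{t\in[T,T+1]:\rad(u(t))>(\sqrt\Lambda+\varepsilon)t\bigr\}}=0.
\end{equation}
\end{enumerate}
In particular, a solution is entire in space on a set of times of positive
measure if and only if it is elementary.
\end{theorem}

Loss of entire analyticity and failure of radius growth, which were
exhibited in \cite{CLNZ} for models, thus occur for the unmodified
equations.

\begin{corollary}\label{cor:trig}
Let \(u^{\rm in}\) be any trigonometric polynomial for which \(u\) is not
elementary.  Then there are arbitrarily small times \(0<t_1<t_2\) such that
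\[
 \infty=\rad(u(0))>\rad(u(t_1))>\rad(u(t_2)).
\]
\end{corollary}

Since planar flows solve the three-dimensional equations, the corollary
also gives examples on \(\T^3\).

Theorem~\ref{thm:main} rests on two statements about differential
polynomials.  Let
\[
 \mathcal R=\CC[X_\alpha:\ \alpha_1+\alpha_2\geq1,\ \alpha_1\leq3],
\]
and write \(P[\psi]\) for the value of \(P\in\mathcal R\) at
\(X_\alpha=\partial^\alpha\psi\).  Equation \eqref{eq:stream} can be solved
for \(\partial_1^4\psi\).  Hence every polynomial in \(u\) and its
derivatives reduces, by means of the equation, to an element of
\(\mathcal R\).  The first statement is local and concerns complex
solutions.

\begin{theorem}\label{thm:jet}
There is a nonzero \(P_*\in\mathcal R\) with the following property.  Let
\(R\geq1\), and let \(\psi\) be a holomorphic solution of \eqref{eq:stream}
in a neighborhood of \(\mathcal E_1\), where
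\[
 \mathcal E_r=\bigl\{(x,t)\in\CC^2\times\CC:
 R^{-2}\abs{x-x_0}^2+\abs{t-t_0}^2\leq r^2\bigr\}.
\]
Then, for \(0<r<1\) and with \(C_r\) depending only on \(r\),
\begin{equation}\label{eq:Schottky}
 \sup_{\mathcal E_r}\log(1+\abs{\nabla\psi})
 \leq C_r\Bigl(1+\log^+\frac1{\abs{P_*[\psi](x_0,t_0)}}\Bigr).
\end{equation}
Every solution that is holomorphic on the product of \(\CC^2\) and a disc
satisfies \(P_*[\psi]=0\).
\end{theorem}

The second statement excludes any additional equation of this kind.

\begin{theorem}\label{thm:trans}
Let \(u=\nabla^\perp\psi\) be a solution of \eqref{eq:NS} that is not
elementary, and let \(P\in\mathcal R\) be nonzero.  Then there is \(C\) such
that \(\norm{P[\psi](t)}_{L^\infty(\T^2)}\geq e^{-Ct}\) for all large \(t\).
\end{theorem}

\subsection*{Relation to previous work}

The closest rigidity theorems assume that only finitely many frequencies
occur.  Elgindi, Hu, and \v Sver\'ak \cite{EHS} proved that a mean-zero Euler
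flow on \(\T^2\) with finite Fourier support has its frequencies on a line or
a circle.  Kishimoto and Yoneda \cite{KY} treated three dimensions,
including the viscous case.  Li, Liu, and Zhang \cite{LLZ} considered
cylinders, with finitely many frequencies in the periodic variable.
Theorem~\ref{thm:main} obtains the alternative of \cite{EHS} for viscous flow
from superexponential decay alone.

Sharp upper bounds for the radius are known for a Burgers example \cite{HS}
and for the cheap Navier--Stokes equation \cite{LNZ}.  Like \cite{CLNZ},
these works use an explicit formula or a favorable sign.  Li and Sinai
\cite{LS} constructed singularities of complex-valued Navier--Stokes
solutions, and complex singularities of planar Euler flows were studied
numerically in \cite{PMFB}.  Lower bounds linear in time on the torus follow
from the Gevrey method \cite{FT,ALN}; their optimality is left open in
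\cite{ALN}.  The lower bound in Theorem~\ref{thm:main}(b) is a routine
instance of that method, and the contribution here is the upper bound.

Several ideas come from other fields.  Producing a differential equation
for entire maps by a dimension count and the lemma on the logarithmic
derivative is the method of jet differentials of Green and Griffiths
\cite{GG}; see also \cite{Dem}.  Studying a nonlinear equation through the
Galois groups of its variational equations follows Morales-Ruiz, Ramis, and
Sim\'o \cite{MRS}.  We also rely on the expansion of Foias and Saut
\cite{FS87} and on Katz's analysis of hypergeometric equations \cite{Katz}.

\subsection*{Mechanisms behind the proofs}

Where a complex solution is very large, \eqref{eq:stream} is close to the
stationary Euler equation \(J(\psi,\Delta\psi)=0\).  This is not in itself a
contradiction, because that equation has many local solutions.  However,
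its general solution depends on three free functions, while that of
\eqref{eq:stream} depends on four.  There are consequently more differential
polynomials than there are ways for them to grow, and some nonzero \(P_*\)
is \emph{small} wherever the velocity is large.  Since \(\log|P_*[\psi]|\) is
subharmonic, the velocity can be large only if \(P_*[\psi]\) is small at the
center as well.

For Theorem~\ref{thm:trans}, we sum the large-time expansion of \(\psi\) in
powers of one extreme mode \(Z\).  The coefficients solve inhomogeneous
hypergeometric equations in \(Z\).  An additional equation for \(\psi\) would
give an additional linear equation for certain solutions of the linearized
problem, and Galois conjugation preserves both.  Alternating between the
modes \(p\) and \(-p\), which are both present because \(u\) is real, we
generate so many linearized solutions that no additional linear equation
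can hold.

Section~\ref{sec:jet} proves Theorem~\ref{thm:jet}, and
Section~\ref{sec:trans}, which is independent of it, proves
Theorem~\ref{thm:trans}.  Section~\ref{sec:radius} deduces
Theorem~\ref{thm:main}.  Section~\ref{sec:scope} describes the limits of the
method.

\section{Complex solutions: a universal differential polynomial}
\label{sec:jet}

\subsection{Jets at large Reynolds number}

Let \(\mathcal P=\CC[X_\alpha:\alpha_1+\alpha_2\geq1]\), with its natural
derivations \(\partial_1,\partial_2,\partial_t\).  We abbreviate
\(X_1=X_{(1,0,0)}\) and \(X_2=X_{(0,1,0)}\).  Let
\(\mathsf L,\mathsf J\in\mathcal P\) represent the left and right sides of
\eqref{eq:stream}.  If \(\psi\) is a solution and \(\epsilon\) is a constant,
then \(\epsilon\psi\) satisfies \(\mathsf J=\epsilon\mathsf L\).  We therefore
set
\[
 A=\mathcal P[\epsilon]\big/\bigl(\partial^\alpha(\mathsf J-\epsilon\mathsf L)\bigr)_\alpha,
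 \qquad A_1=A[X_1^{-1}],\quad A_2=A[X_2^{-1}],\quad A_{12}=A[X_1^{-1},X_2^{-1}],
\]
and \(E_\bullet=A_\bullet/\epsilon A_\bullet\) for \(\bullet=1,2,12\).  Give
\(X_\alpha\) \emph{weight} \(\alpha_1+\alpha_2+2\alpha_3\) and \emph{degree}
one, and give \(\epsilon\) weight zero and degree one.  All these rings are
then graded by both weight and degree.

Locally, stationary Euler flows solve \(\Delta\phi=F(\phi,t)\).  To count
their jets, let \(B\) be the polynomial ring in variables \(Y_\alpha\), with
\(\alpha\ne0\) and \(\alpha_1\leq1\), and \(F_{nl}\), with \(n,l\geq0\).  Here
\(Y_\alpha\) has weight \(\alpha_1+\alpha_2+2\alpha_3\) and degree one, while
\(F_{nl}\) has weight \(2+2l\) and degree \(1-n\).

\begin{lemma}\label{lem:Euler}
Multiplication by \(\epsilon^n\) induces an isomorphism
\(E_\bullet\to\epsilon^nA_\bullet/\epsilon^{n+1}A_\bullet\).  The rings \(E_1\)
and \(E_2\) embed in \(E_{12}\), and \(E_1\cap E_2\) embeds in \(B\) with
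weight and degree preserved.
\end{lemma}

\begin{proof}
Put \(W_\alpha=\partial^\alpha(\mathsf J/X_2)\) and
\(W'_\alpha=\partial^\alpha(\mathsf L/X_2)\).  The relations of \(A_2\) are
generated by the elements \(W_\alpha-\epsilon W'_\alpha\).  The sum
\(W_\alpha+X_{\alpha+(3,0,0)}\) involves only variables \(X_\beta\) with
\(\beta_1\leq\alpha_1+2\).  Hence \(\mathcal P[X_2^{-1}]\) is a polynomial ring
in the \(W_\alpha\) over
\[
 \CC[X_\beta:\beta_1\leq2][X_2^{-1}]\cong E_2.
\]
Modulo \(\epsilon^{n+1}\), the substitution
\(W_\alpha\mapsto W_\alpha-\epsilon W'_\alpha\) is an automorphism, because it
is the identity modulo \(\epsilon\).  Thus
\(A_2/\epsilon^{n+1}\cong E_2[\epsilon]/\epsilon^{n+1}\).  This proves the first
assertion for \(A_2\).  It follows for \(A_{12}\) by localization and for
\(A_1\) by a rotation through a right angle.  Since \(E_1\) and \(E_2\) are
domains, they embed in their common localization \(E_{12}\).

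Let \(\phi\in B[[x_1,x_2,t]]\) be the formal solution of
\[
 \Delta\phi=\sum_{n,l}F_{nl}\frac{\phi^nt^l}{n!\,l!},\qquad
 \phi(0)=0,\qquad \partial^\alpha\phi(0)=Y_\alpha\quad(\alpha\ne0,\ \alpha_1\leq1).
\]
Then \(J(\phi,\Delta\phi)=0\).  The assignment
\(X_\alpha\mapsto\partial^\alpha\phi(0)\) therefore defines a homomorphism
\(E_{12}\to B[Y_1^{-1},Y_2^{-1}]\), where \(Y_1,Y_2\) are the images of
\(X_1,X_2\).  It preserves both gradings, by scaling.  The image of
\(X_{(2,n,l)}\) is \(Y_2^nF_{nl}\) plus a polynomial in the \(Y_\alpha\) and in
those \(F_{n'l'}\) for which \(l'<l\), or \(l'=l\) and \(n'<n\).  This
triangular form shows that the homomorphism is injective on \(E_2\), and
hence on \(E_{12}\).  It maps \(E_1\cap E_2\) into
\(B[Y_1^{-1}]\cap B[Y_2^{-1}]=B\).
\end{proof}

We can now find a polynomial that decays at large amplitude.

\begin{proposition}\label{prop:P}
There are a nonzero \(P_*\in\mathcal R\), homogeneous in weight, and
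constants \(C,N\) such that every holomorphic solution of \eqref{eq:stream}
satisfies, at every point,
\begin{equation}\label{eq:P-decay}
 \abs{P_*[\psi]}\leq C\,\frac{\Xi^N}{U},\qquad\text{where}\quad
 U=(1+\abs{\nabla\psi}^2)^{1/2},\quad
 \Xi=1+\max_{\abs\alpha\leq N}\frac{\abs{\partial^\alpha\nabla\psi}}U.
\end{equation}
\end{proposition}

\begin{proof}
\noindent\emph{Step 1: a filtration.}
Let \(\mathcal R_w\) be the part of \(\mathcal R\) of weight \(w\), and
\(B_{w,d}\) the part of \(B\) of weight \(w\) and degree \(d\).  For
\(P\in\mathcal R_w\), the polynomial \(\widetilde P=\epsilon^wP(X/\epsilon)\)
has weight \(w\) and degree \(w\).  Let \(\mathcal F_w^n\) consist of those
\(P\) for which \(\widetilde P\) belongs to both \(\epsilon^nA_1\) and
\(\epsilon^nA_2\).  By Lemma~\ref{lem:Euler}, such a \(P\) has leading
coefficients in \(E_1\) and in \(E_2\), and they agree in \(E_{12}\).  Hence
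\(\mathcal F_w^n/\mathcal F_w^{n+1}\) embeds in \(B_{w,w-n}\).

\smallskip
\noindent\emph{Step 2: the count.}
Suppose that \(\mathcal F_w^{w+1}=0\) for every \(w\).  Then
\(\dim\mathcal R_w\leq\sum_{d\geq0}\dim B_{w,d}\), so that for \(\beta>0\),
\begin{equation}\label{eq:count}
 \sum_we^{-\beta w}\dim\mathcal R_w
 \leq\sum_{w}\sum_{d\in\Z}e^{-\beta(w-3d/4)}\dim B_{w,d}.
\end{equation}
Both sides are products over the generators.  For \(\rho,\lambda>0\),
dominated convergence gives, as \(\beta\to0\),
\[
 -\sum_{n,l\geq0}\log\bigl(1-e^{-\beta(\rho+\lambda n+2l)}\bigr)
 =\sum_{j\geq1}\frac{e^{-j\beta\rho}}{j(1-e^{-j\beta\lambda})(1-e^{-2j\beta})}
 \sim\frac{c_0}{\lambda\beta^2},\qquad c_0=\frac12\sum_{j\geq1}j^{-3}.
\]
The generators of \(\mathcal R\) form four such families with \(\lambda=1\).
On the generators of \(B\), the quantity \(w-3d/4\) takes the values
\(\frac14+n+2l\) twice, the values \(\frac54+\frac34n+2l\) once, and the
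values \(\frac54+2l\) once.  The last family contributes only
\(O(\beta^{-1})\).  The logarithms of the two sides of \eqref{eq:count} are
thus asymptotic to \(4c_0\beta^{-2}\) and \((2+\frac43)c_0\beta^{-2}\), which
is impossible.  We may therefore choose \(w\) and a nonzero
\(P_*\in\mathcal F_w^{w+1}\).

\smallskip
\noindent\emph{Step 3: evaluation.}
If \(\abs{\partial_1\psi},\abs{\partial_2\psi}\leq1\), then \eqref{eq:P-decay}
holds because \(P_*\) is a polynomial.  Otherwise let \(\partial_j\psi\) be
the larger of the two components at the given point.  In \(A_j\) we have
\(\widetilde P_*=\epsilon^{w+1}G_j\), where \(G_j\) is a fixed polynomial in
\(\epsilon\), the \(X_\alpha\), and \(X_j^{-1}\).  Evaluate this identity at
the numbers \(\epsilon=1/\partial_j\psi\) and
\(X_\alpha=\epsilon\,\partial^\alpha\psi\), which satisfy the relations of
\(A\).  The result is \(P_*[\psi]=\epsilon G_j\).  Since \(X_j=1\) and
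\(\abs\epsilon\leq\sqrt3/U\), this gives \eqref{eq:P-decay}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:jet}}

The remaining point is that \(\log\Xi\) is small on average.  This is a form
of Nevanlinna's lemma on the logarithmic derivative, and we include the
argument.

\begin{proof}[Proof of Theorem~\ref{thm:jet}]
Use the affine coordinates in which \(\mathcal E_r\) is the ball
\(B_r\subset\CC^3\).  Since \(R\geq1\), derivatives in the original variables
are bounded by the corresponding derivatives in the new ones.  The function
\(V=\log U\) is nonnegative and plurisubharmonic.  Put
\(M(r)=2+\sup_{B_r}V\), and let \(\Theta\) denote the parenthesis on the
right of \eqref{eq:Schottky}, which we may assume finite.

Let \(\frac12\leq r'<r''\leq1\), and set
\[
 h=r''-r',\qquad r=r'+h/2,\qquad M=M(r''),\qquad \rho=h/(4M).
\]
For \(z\in B_r\), let \(V_\rho(z)\) be the mean of \(V\) over \(B(z,\rho)\).  On
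\(B(z,\rho^2)\), the sub-mean-value inequality gives
\(V\leq(1-\rho)^{-6}V_\rho(z)\leq V_\rho(z)+C\).  By Cauchy's estimates,
\[
 \log\Xi(z)\leq C\log(1/\rho)+V_\rho(z)-V(z).
\]
Furthermore,
\(\int_{B_r}V_\rho\leq\int_{B_{r+\rho}}V\leq\int_{B_r}V+C\rho M\).  The mean of
\(\log\Xi\) over \(B_r\) is therefore at most \(C\log(M/h)\).

Now average the logarithm of \eqref{eq:P-decay} over \(B_r\).  Since
\(\log|P_*[\psi]|\) is subharmonic, the mean of \(V\) over \(B_r\) is at most
\(\Theta+C\log(M/h)\).  A second use of the sub-mean-value inequality,
followed by \(\log s\leq2\sqrt s\) and Young's inequality, yields
\[
 M(r')\leq Ch^{-6}\bigl(\Theta+\log(M/h)\bigr)
 \leq\tfrac12M(r'')+C\Theta h^{-13}.
\]
Iterate this with the steps \(h_n=(1-r')(1-\eta)\eta^n\), where
\(\frac12<\eta^{13}<1\).  As \(M(1)\) is finite, we obtain
\(M(r')\leq C\Theta(1-r')^{-13}\), which proves \eqref{eq:Schottky}.

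Finally, let \(\psi\) be holomorphic on the product of \(\CC^2\) and a disc,
and suppose that \(P_*[\psi](x_0,t_0)\ne0\).  After a parabolic rescaling we
may let \(R\to\infty\) in \eqref{eq:Schottky}.  By Liouville's theorem,
\(\nabla\psi\) depends only on \(t\).  Then \(\lambda(\psi+v\cdot x)\) is a
solution for all \(\lambda\in\CC\) and \(v\in\CC^2\).  If
\(v\ne-\nabla\psi(t_0)\), the value of \(P_*\) on this solution at
\((x_0,t_0)\) is a polynomial in \(\lambda\) that tends to zero at infinity,
by \eqref{eq:P-decay}.  It thus vanishes for all \(\lambda\) and, by
continuity, all \(v\).  This is a contradiction.
\end{proof}

\section{Periodic solutions: large-time expansion and differential transcendence}
\label{sec:trans}

Throughout this section, \(u\) is a fixed solution that is not elementary.

\subsection{The Foias--Saut series and its levels}

For an \emph{exponent} \(\kappa=(k,\mu)\in\CC^2\times\CC\), put
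\[
 \e_\kappa=e^{ik\cdot x-\mu t},\qquad
 \mathcal D(\kappa)=(k\cdot k)(k\cdot k-\mu),
\]
so that \((\Delta^2-\partial_t\Delta)\e_\kappa=\mathcal D(\kappa)\e_\kappa\).  We
call \(\kappa\) \emph{harmonic} if \(k\cdot k=0\), \emph{viscous} if
\(\mu=k\cdot k\), and \emph{characteristic} in either case.  We write
\(k^\sharp=(k,k\cdot k)\).

We use the following results of Foias and Saut \cite{FS84,FS87}; see
\cite{FHS} for a survey.  As \(t\to\infty\), the stream function has, in
every Sobolev norm, an asymptotic expansion
\[
 \Psi=\sum_{\kappa=(k,\mu)\in\Z^3}\Psi_\kappa(t)\,\e_\kappa,\qquad k\ne0,\quad\mu\geq\Lambda.
\]
The \(\Psi_\kappa\) are polynomials, and finitely many \(k\) occur for each
\(\mu\).  The part \(\Psi^0\) with \(\mu=\Lambda\) is nonzero, has constant
coefficients, and involves only \(\abs k^2=\Lambda\).  Two solutions with the
same expansion coincide.

The series \(\Psi\) solves \eqref{eq:stream} formally.  By the equation, the
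expansion may also be differentiated in time, so \(P[\Psi]\) is the expansion
of \(P[\psi]\).  Since \(u\) is real, the support of \(\Psi\) is invariant
under \(k\mapsto-k\).  Since \(u\) is not elementary,
\begin{equation}\label{eq:nonelementary}
 \Psi\ne\Psi^0,\quad\text{and the frequencies of \(\Psi\) are not all parallel.}
\end{equation}
Indeed, \(\Psi^0\) is itself a solution, and if the frequencies were parallel,
then all translates of \(\psi\) in the orthogonal direction would have the
same expansion.

Let \(S=\{k:k^\sharp\in\supp\Psi\}\), and let \(\mathcal C\subset\R^3\) be the
convex cone generated by the \(k^\sharp\) with \(k\in S\).  A
noncharacteristic point of \(\supp\Psi\) is a sum of two others, so
\(\supp\Psi\subset\mathcal C\).  The section \(\mu=1\) of \(\mathcal C\) is the
convex hull of the points \(k/\abs k^2\), \(k\in S\).  By symmetry and
\eqref{eq:nonelementary}, it contains the origin in its interior.  These
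points can accumulate only at the origin, so the section is a polygon.  We
call \(p\in S\) a \emph{vertex} if \(p/\abs p^2\) is a vertex of this polygon.

Given a vertex \(p\), we define the \emph{\(p\)-coordinates} \((a,m,\delta)\) of
an exponent by
\[
 k=ap+mp^\perp,\qquad \mu=\abs p^2(a+\delta).
\]
Integer exponents have rational coordinates.  The exponent is harmonic if
\(a^2+m^2=0\) and viscous if \(a^2-a+m^2=\delta\).  The passage from \(p\) to
the vertex \(-p\) changes the coordinates by
\begin{equation}\label{eq:flip}
 (a,m,\delta)\longmapsto(-a,-m,\delta+2a).
\end{equation}
The pair \(\gamma=(m,\delta)\) is the \emph{level} of the exponent.  Its
\emph{height} is \(h_p=\Re(\delta-\lambda_pm)\), where \(\lambda_p\in\R\) is
chosen so that \(h_p>0\) on \(\mathcal C\) away from the ray through
\(p^\sharp\).  We fix \(p_0\in S\) with \(\abs{p_0}^2=\Lambda\).  Since
\(\abs k^2>k\cdot p_0\) for all other \(k\in S\), both \(\pm p_0\) are vertices,
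and we take \(\lambda_{\pm p_0}=0\).  We also fix a vertex \(q\) not parallel
to \(p_0\).

A \emph{series} is a formal sum \(\phi=\sum\phi_\kappa(x,t)\e_\kappa\) with
polynomial coefficients and with support in
\(\kappa^0+(\mathcal C\cap\Z^3)\) for some \(\kappa^0\in\CC^3\).  The coset
\(\kappa^0+\Z^3\) is its \emph{class}.  In the variables
\[
 \zeta=ip\cdot x-\abs p^2t,\qquad y=p^\perp\cdot x,\qquad\tau=\abs p^2t,
 \qquad Z=e^\zeta,\qquad\theta=\partial_\zeta,
\]
we have \(\e_\kappa=Z^ae^{imy-\delta\tau}\).  Grouping terms by level, we write
\(\phi=\sum_\gamma e^{imy-\delta\tau}\phi_\gamma\).  Only finitely many levels
have height below a given bound, and \(\Re a\) is bounded below on each.  A
level is called \emph{finite} or \emph{infinite} according to the number of
its terms.

Parallel modes do not interact, so the level \((0,0)\) of \(\Psi\) solves the
heat equation and equals \(cZ\) with a constant \(c=c_p\ne0\).  Let
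\[
 \mathcal L\phi=\Delta^2\phi-\partial_t\Delta\phi-J(\Psi,\Delta\phi)-J(\phi,\Delta\Psi),
\]
and let \(\mathcal L_0\) be the same operator with \(cZ\) in place of \(\Psi\).
Then \(\mathcal L_0\) preserves levels, while \(\mathcal L-\mathcal L_0\) strictly
increases heights.  A direct computation gives
\(\mathcal L_0(e^{imy-\delta\tau}f(\zeta))=\abs p^4e^{imy-\delta\tau}L_\gamma f\),
where
\begin{equation}\label{eq:hyper}
 L_\gamma=(\theta^2+m^2)(\theta^2-\theta+m^2-\delta)-cmZ(\theta^2+m^2-1).
\end{equation}
If \(f\) is multiplied by a monomial in \((y,\tau)\), the same formula holds up
to terms of lower degree in \((y,\tau)\).  The exponents of \(L_\gamma\) at
\(Z=0\), which we call the \emph{roots} of \(\gamma\), are
\[
 \pm im\quad\text{and}\quad\tfrac12\pm\sqrt D,\qquad D=\tfrac14+\delta-m^2.
\]
They give the harmonic and viscous exponents on that level.  For \(m\ne0\),
two formal solutions at \(Z=\infty\) have exponential factors
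\(\exp(\pm2\sqrt{cmZ})\).  The other two are regular, with exponents
\[
 \pm b,\qquad b=\sqrt{1-m^2}.
\]

Let \(\mathcal H\) be the set of entire functions \(f(\zeta)\) that satisfy a
linear differential equation, monic in \(\theta\), with coefficients in
\(\CC[Z]\).  Equivalently, the derivatives of \(f\) generate a finite
\(\CC[Z]\)-module, so \(\mathcal H\) is a differential ring.  Such an equation
is regular singular at \(Z=0\).  Thus each \(f\in\mathcal H\) has a unique
expansion \(\sum_af_a(\zeta)Z^a\), in which the \(f_a\) are polynomials of
bounded degree and \(a\) runs through finitely many progressions
\(a_0,a_0+1,\ldots\).  Conversely, every formal solution of this shape
converges.

The next lemma will allow us to return from one grouping to a series, and
then to regroup at another vertex.

\begin{lemma}\label{lem:support}
Let \(\phi\) be a formal sum with polynomial coefficients and exponents in one
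class, and let \(\mathcal L\phi=0\).  Suppose that, for some vertex \(p\),
finitely many levels have height below any given bound and \(\Re a\) is
bounded below on each level.  Then every point of \(\supp\phi\) lies in
\(\kappa+\mathcal C\) for some characteristic \(\kappa\in\supp\phi\), and
\(\phi\) is a series.  For every vertex,
\(\phi_\gamma\in\mathcal H[y,\tau]\) and \(\Psi_\gamma\in\mathcal H[\tau]\).
\end{lemma}

\begin{proof}
If \(\mathcal D(\kappa)\ne0\), then \(\Delta^2-\partial_t\Delta\) acts on the
polynomial multiples of \(\e_\kappa\) bijectively and preserves their degree.
Hence, if such a \(\kappa\) belongs to \(\supp\phi\), so does \(\kappa-\nu\) for
some \(\nu\in\supp\Psi\).  This step lowers the height, or else lowers \(a\) by
one on the same level.  It can be repeated only finitely often, which proves
the first assertion.

Within a class, \(\Im k\) is fixed.  The harmonic exponents of \(\phi\) have
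\(\abs{\Re k}=\abs{\Im k}\), and their \(\Re\mu\) is bounded below because the
height is.  The viscous ones have \(\Re\mu=\abs{\Re k}^2-\abs{\Im k}^2\).  Since
\(\mathcal C\supset\{\mu\geq C\abs k\}\) for some \(C\), all of them lie in one
translate of \(\mathcal C\).  Thus \(\phi\) is a series.

For the last assertion, argue by induction on the height, first for \(\Psi\)
and then for \(\phi\).  The equation on level \(\gamma\) has the form
\(\mathcal L_0(e^{imy-\delta\tau}\phi_\gamma)=e^{imy-\delta\tau}F\), with
\(F\in\mathcal H[y,\tau]\) built from levels already treated.  At most four
exponents on the level are characteristic, so the coefficients of
\(\phi_\gamma\) have bounded degree.  By descending induction on the degree in
\((y,\tau)\), the coefficient \(f\) of each monomial satisfies
\(L_\gamma f\in\mathcal H\).  Hence \(f\in\mathcal H\).
\end{proof}

\subsection{The first infinite level}

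We next locate an infinite chain of modes, generated by repeated interaction
with \(p_0\).

\begin{lemma}\label{lem:infinite}
For the vertex \(p_0\), the series \(\Psi\) has an infinite level
\(\gamma_0=(m_0,\delta_0)\) with
\[
 m_0\ne0,\qquad D_0:=\tfrac14+\delta_0-m_0^2\geq0.
\]
For each of \(\pm p_0\), all levels of \(\Psi\) with \(\delta<\delta_0\) are finite.
\end{lemma}

\begin{proof}
Use units in which \(\abs{p_0}=1\), and put \(\Phi=\Psi-\Psi^0\).  By reality,
the supports of \(\Psi^0\) and \(\Phi\), written in \(p_0\)-coordinates, are
invariant under the map \eqref{eq:flip}.  Since \((\Delta+1)\Psi^0=0\),
\begin{equation}\label{eq:Phi}
 \mathcal L_0\Phi=J\bigl(\Psi-cZ,(\Delta+1)\Phi\bigr).
\end{equation}
Let \(\delta_0\leq\infty\) be the least height of an exponent of \(\Phi\) with
\(m\ne0\).  Let \(\Phi'\) be the part of \(\Phi\) of height less than
\(\delta_0\); all its exponents have \(m=0\).

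\smallskip
\noindent\emph{Step 1: the source.}
At heights at most \(\delta_0\), the right side of \eqref{eq:Phi} equals
\(J(\Psi^0,(\Delta+1)\Phi')\), which has no term with \(m=0\).  Hence \(\Phi'\)
solves the heat equation, and its exponents are of the form
\((r,0,r^2-r)\) with \(\abs r>1\).  In particular, the levels below
\(\delta_0\) are finite.  By reality, the same holds for \(-p_0\).

Such an exponent, paired with an exponent \((\beta,m,1-\beta)\) of \(\Psi^0\)
with \(m\ne0\), contributes a nonzero multiple of \(Z^{r+\beta}\) on the level
\((m,r^2-r+1-\beta)\).  If there is no such pair, then \(\delta_0<\infty\) by
\eqref{eq:nonelementary}.  Otherwise, by symmetry, the least height of these
contributions is attained for a single value \(r>1\) and a single value
\(\beta\in[0,1)\).  The lowest contributions cannot cancel, so their height is
at least \(\delta_0\).  In either case \(\delta_0\) is finite.

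Choose a level \(\gamma_0=(m_0,\delta_0)\) of \(\Phi\) with \(m_0\ne0\).  The
source on this level is zero or a multiple of one monomial \(Z^{r+\beta}\),
where
\begin{equation}\label{eq:source}
 r>1,\qquad0\leq\beta<1,\qquad\beta^2+m_0^2=1,\qquad
 \delta_0-m_0^2=r^2-r+\beta^2-\beta.
\end{equation}

\smallskip
\noindent\emph{Step 2: the level does not terminate.}
Let \(a\) be the least exponent in \(\Phi_{\gamma_0}\).  Symmetry and the
minimality of \(\delta_0\) give \(a\geq0\).  Either \(a\) is a viscous root, or
\(a=r+\beta\).  In the first case \(a^2+m_0^2=\mu>1\) and
\(D_0=(a-\frac12)^2\).  In the second case \(a^2+m_0^2>\beta^2+m_0^2=1\) and
\(D_0=r^2-r+(\beta-\frac12)^2\).  Thus \(D_0\geq0\) and \(a^2+m_0^2>1\).

Suppose that the exponents of \(\Phi_{\gamma_0}\) in \(a+\Z\) have a largest
element \(a_*\).  By \eqref{eq:hyper}, the coefficient of \(Z^{a_*+1}\) in
\(\mathcal L_0\Phi\) is \(-cm_0(a_*^2+m_0^2-1)\ne0\) times that of \(Z^{a_*}\) in
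\(\Phi\).  The source is therefore present and \(a_*+1=r+\beta\).  In
particular, \(a\) is a viscous root, that is, a zero of the convex function
\[
 \chi(z)=z^2-z-(r^2-r)-(\beta^2-\beta).
\]
Now \(\chi(a_*)=2(r-1)(\beta-1)<0\).  Hence \(a\leq a_*-1\), so that
\(r+\beta\geq2\).  It follows that \(r(r-1)>1-\beta\geq\beta(1-\beta)\), which
means \(\chi(0)<0\).  By convexity, \(\chi\) has no zero in \([0,a_*]\).  This
contradiction shows that \(\gamma_0\) is infinite.
\end{proof}

\subsection{Galois groups of the levels}

We recall the facts that we need from Picard--Vessiot theory
\cite[Chapters 1, 3, 5, and 8]{vdPS}.  Every finite subset of \(\mathcal H\) lies
in a Picard--Vessiot extension \(K\) of \(\CC(Z)\), consisting of meromorphic
functions of \(\zeta\).  Its Galois group \(G\) is a linear algebraic group.  The
Lie algebra \(\g\) consists of the \(\CC(Z)\)-derivations of \(K\) that commute
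with \(\theta\).  Both \(G\) and \(\g\) preserve \(K\cap\mathcal H\), and their
elements extend to larger Picard--Vessiot extensions.  Further:
\begin{itemize}
\item The monodromy \(\zeta\mapsto\zeta+2\pi i\) belongs to \(G\).  The
algebraic closure of \(\CC(Z)\) in \(K\) is \(\CC(Z^{1/n})\) for some \(n\), so the
monodromy generates \(G/G^0\).
\item Multiplication of each term \(f_a(\zeta)Z^a\) by \(\Im a\) defines a
semisimple element \(\mathsf H\in\g\).
\item Once \(K\) is identified with a field of formal solutions at infinity,
\(G\) contains the formal monodromy and the exponential torus.  In particular,
some \(\mathsf E\in\g\) multiplies by \(\rho\) each formal solution with
exponential factor \(\exp(\rho\sqrt Z)\).
\end{itemize}
We always take \(K\) large enough to contain the functions under discussion.

Let \(V_\gamma=\ker L_\gamma\).  We call \(\gamma\) \emph{admissible} if
\(im\notin\Q\) and \(4b\) is not an odd integer.  Every level with
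\(m\in\Q\setminus\{0\}\) is admissible, because \(15/16\) and \(7/16\) are not
rational squares.

\begin{lemma}\label{lem:group}
Let \(\gamma\) be admissible.  Then \(im\notin\pm b+\Q\), and the \(G\)-module
\(V_\gamma\) has exactly one composition factor \(V'_\gamma\) of dimension greater
than one.  If \(\frac12+\sqrt D\notin\pm b+\Z\), then \(V'_\gamma=V_\gamma\).
Otherwise \(V'_\gamma\) has dimension two and exponents \(\pm im\) at zero, and
the other factors are those of \(Z^{\pm b}\).  The image of \(\g\) in
\(\operatorname{End}V'_\gamma\) is \(\mathfrak{sl}_2\), \(\mathfrak{sp}_4\), or
\(\mathfrak{sl}_4\) in its standard representation.
\end{lemma}

\begin{proof}
If \(im\mp b=r\in\Q\), then \(r^2-2imr=1\), and so \(im\in\Q\).  This proves the
first claim.  The operator \eqref{eq:hyper} is hypergeometric of type
\((4,2)\).  For such operators, the composition factors are found by canceling
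pairs of exponents at zero and infinity that are congruent modulo \(\Z\).
Each canceled exponent \(a\) gives the factor of \(Z^a\), and the hypergeometric
operator that remains is irreducible \cite[\S\S3.2 and 3.7]{Katz}.  Here the
harmonic roots never cancel.  The viscous roots have sum one, so they cancel
together or not at all.  This gives the stated factors.  The Wronskian of
\(L_\gamma\) is a multiple of \(Z\), so \(G\) acts with determinant one on
\(V_\gamma\) and on \(V'_\gamma\).

Suppose that \(V'_\gamma\) is reducible under \(G^0\).  The cyclic group
\(G/G^0\) then has a nontrivial character in \(\operatorname{End}_{G^0}V'_\gamma\).
Hence \(V'_\gamma\cong V'_\gamma\otimes Z^r\) for some \(r\in\Q\setminus\Z\).  In
dimension two, the set \(\{\pm im\}\) is invariant modulo \(\Z\) under
translation by \(r\), so \(im\in\Q\).  In dimension four the same holds for
\(\{\pm b\}\), so \(2b\in\frac12+\Z\).  Both are excluded.

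The image of \(\g\) is therefore irreducible and semisimple.  Besides the
listed algebras, the only possibilities are \(\mathfrak{sl}_2\) acting on binary
cubics and \(\mathfrak{so}_4\).  The first is impossible because \(\mathsf E\) has
eigenvalues \(\pm2\sqrt{cm},0,0\).  In the second, \(G\) acts by similitudes of a
quadratic form.  The two nonzero eigenlines of \(\mathsf E\) are isotropic, and
\(\ker\mathsf E\) is the orthogonal complement of their sum.  The formal
monodromy, with multiplier \(\omega\) say, exchanges these lines and so has
determinant \(-\omega\) on their sum.  Its eigenvalues on \(\ker\mathsf E\) are
\(e^{\pm2\pi ib}\).  The total determinant is one, so \(\omega=-1\).  Its
determinant on \(\ker\mathsf E\) is thus also \(-\omega\).  It must then exchange
the two isotropic lines of that plane, and its trace \(2\cos2\pi b\) vanishes.
This contradicts admissibility.
\end{proof}

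Let \(K_\Psi\) be the differential field generated over \(\CC(Z)\) by the
coefficients of all the polynomials \(\Psi_\gamma\in\mathcal H[\tau]\).  It
depends on the vertex.  We call an admissible level \(\gamma\)
\emph{independent} if the Galois group of \(L_\gamma\) over \(K_\Psi\) acts
irreducibly on \(V'_\gamma\).  The following criterion is of
Goursat--Kolchin--Ribet type; compare \cite[\S1.8]{Katz}.

\begin{lemma}\label{lem:independent}
An admissible level \(\gamma=(m,\delta)\) is independent in each of the following
cases:
\begin{enumerate}
\item[(a)] \(m\notin\Q\);
\item[(b)] the vertex is \(\pm p_0\), \(m^2=m_0^2\), and \(\delta\notin\R\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(K_n\) be the differential field generated by the levels of \(\Psi\) of
height at most \(n\).  The Galois groups of \(L_\gamma\) over the \(K_n\) form a
decreasing chain of algebraic groups, which stabilizes at the group over
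\(K_\Psi\).  It therefore suffices to treat one \(K_n\).  Let \(\Gamma\) be the
finite set of infinite levels \(\gamma'=(m',\delta')\) of \(\Psi\) with height at
most \(n\) and \(m'\ne0\).  They are rational and admissible.  Write
\(\rho_\gamma\) and \(\rho_{\gamma'}\) for the representations of \(\g\) on
\(V'_\gamma\) and \(V'_{\gamma'}\).

We claim that \(\ker\rho_{\gamma'}\ne\ker\rho_\gamma\) for \(\gamma'\in\Gamma\).
Otherwise, by Lemma~\ref{lem:group}, the two representations are isomorphic or
dual.  Comparing the eigenvalues of \(\mathsf E\) gives \(m=m'\), which is
impossible in case (a).  In case (b), Lemma~\ref{lem:infinite} gives
\(\delta'\geq\delta_0\) and \(D_0\geq0\).  The viscous roots of \(\gamma'\) are thus
real, whereas those of \(\gamma\) are not.  If both representations have
dimension four, then \(\mathsf H\) is singular on one and invertible on the
other.  If both have dimension two, then the common number \(b\) is both real
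and nonreal.  The claim follows.

The image \(\rho_\gamma(\g)\) is simple, and the kernels are distinct maximal
ideals.  Hence each \(\ker\rho_{\gamma'}\) maps onto \(\rho_\gamma(\g)\).  So does
their intersection, which contains their iterated bracket.  Let
\(\mathfrak a\) be the last term of the derived series of this intersection.
Then \(\mathfrak a=[\mathfrak a,\mathfrak a]\) and
\(\rho_\gamma(\mathfrak a)=\rho_\gamma(\g)\).

The image of \(\mathfrak a\) on \(V_{\gamma'}\) is solvable, and hence zero, for
\(\gamma'\in\Gamma\).  The same holds when \(m'=0\), since \(L_{\gamma'}\) then has
constant coefficients.  We show that \(\mathfrak a\) annihilates each
coefficient \(f\) of each level \(\gamma'\) of height at most \(n\), by induction
on the height and descending induction on the power of \(\tau\).  If the level
is finite, \(f\) is algebraic and there is nothing to prove.  Otherwise
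\(\mathfrak a\) annihilates \(L_{\gamma'}f\) by the induction hypothesis.  Then
\(\mathfrak af\subset V_{\gamma'}\), and
\(\mathfrak af=[\mathfrak a,\mathfrak a]f=0\).  Thus \(\mathfrak a\) lies in the Lie
algebra of the subgroup fixing \(K_n\), and that subgroup is irreducible on
\(V'_\gamma\).
\end{proof}

\subsection{Linearized solutions and proof of Theorem~\ref{thm:trans}}

It suffices to prove that \(P[\Psi]\ne0\) for every nonzero \(P\in\mathcal R\),
because the first term of the expansion then gives the lower bound.  Suppose
the contrary, and take a nonzero \(P\) of least degree with \(P[\Psi]=0\).  Its
linearization
\[
 Q=\sum_{\alpha_1\leq3}\frac{\partial P}{\partial X_\alpha}[\Psi]\,\partial^\alpha
\]
is then a nonzero operator.  Let \(\mathcal T\) be the set of nonzero series
\(\phi\) with \(\mathcal L\phi=Q\phi=0\).  We say that \(\kappa\) is
\emph{\(p\)-lowest} for \(\phi\) if it belongs to \(\supp\phi\) and minimizes
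\(h_p\) there.

The next lemma replaces a lowest exponent by another root of the same level.

\begin{lemma}[Change of root]\label{lem:move}
Let \((a,\gamma)\) be \(p\)-lowest for \(\phi\in\mathcal T\).  Suppose that
\(\gamma\) is independent and \(a\notin\pm b+\Q\).  Let \(a'\) be a root of
\(\gamma\) that is congruent modulo \(\Z\) neither to \(\pm b\) nor to another
root.  Then \((a',\gamma)\) is \(p\)-lowest for some \(\phi'\in\mathcal T\), all of
whose levels are levels of \(\phi\).
\end{lemma}

\begin{proof}
Let \(f\ne0\) be the coefficient in \(\phi_\gamma\) of a monomial of highest
degree in \((y,\tau)\).  Since \(\gamma\) has least height, \(f\in V_\gamma\).  Write
\(V'_\gamma=V^+/V^-\) with submodules \(V^-\subset V^+\subset V_\gamma\).  The only
possible monodromy eigenvalues on \(V^-\) and \(V_\gamma/V^+\) are
\(e^{\pm2\pi ib}\).  The exponents of \(f\) lie in \(a+\Q\), so
\(f\in V^+\setminus V^-\).  Also, \(e^{2\pi ia'}\) is an eigenvalue of the
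monodromy on \(V'_\gamma\).  By independence, there is a Galois automorphism
\(g\) over \(K_\Psi\) such that \(gf\) has a nonzero part with exponents in
\(a'+\Z\).  The least exponent of that part is a root, and so equals \(a'\).

Extend \(g\) through a countable tower of Picard--Vessiot extensions of
\(K_\Psi\) to the coefficients of all levels of \(\phi\), and apply it to these
coefficients.  It commutes with \(\theta,\partial_y,\partial_\tau\) and fixes
\(\Psi\).  Hence \(\mathcal L(g\phi)=Q(g\phi)=0\), level by level.  Expand
\(g\phi\) in powers of \(Z\), and let \(\phi'\) be the part in the class of
\((a',\gamma)\).  Both operators preserve classes, so they annihilate \(\phi'\).
By Lemma~\ref{lem:support}, \(\phi'\) is a series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
\noindent\emph{Step 1: a first element of \(\mathcal T\).}
Work at the vertex \(p_0\).  Among the coefficients of
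\(\Psi_{\gamma_0}\in\mathcal H[\tau]\) that have infinitely many terms, let \(f\)
be the one attached to the highest power of \(\tau\).  By
Lemma~\ref{lem:infinite}, \(L_{\gamma_0}f\) is a finite sum of rational powers of
\(Z\).  Hence \(\g f\subset V_{\gamma_0}\), and \(G^0\) acts trivially on
\(W/(W\cap V_{\gamma_0})\), where \(W\) is the \(G\)-module generated by \(f\).  Up
to a power of \(Z\), the function \(f\) is a transcendental entire function of a
root of \(Z\).  Thus \(W\) is not regular singular at infinity, and
\(V'_{\gamma_0}\) must be one of its composition factors.

We claim that \(\mathsf H\xi f\ne0\) for some \(\xi\in\g\); the argument is that
of Mautner's lemma.  Suppose not.  Since \(\mathsf Hf=0\), the subalgebra
\(\mathfrak n\) generated by \([\mathsf H,\g]\) annihilates \(f\).  As \(\mathsf H\) is
semisimple, \(\g\) is the sum of \([\mathsf H,\g]\) and the centralizer of
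\(\mathsf H\), and both normalize \(\mathfrak n\).  The monodromy commutes with
\(\mathsf H\) and also normalizes \(\mathfrak n\).  So \(G\) normalizes
\(\mathfrak n\), and \(\mathfrak nW=0\).  Then \(\mathsf H\) commutes with \(\g\) on
\(V'_{\gamma_0}\) and is a scalar there.  But \(\pm m_0\) are among its
eigenvalues, a contradiction.

For this \(\xi\), the solution \(\xi f\in V_{\gamma_0}\) has a nonreal exponent.
Since \(D_0\geq0\), the only nonreal roots are \(\pm im_0\).  So \(\xi f\) contains
a term \(Z^{is}\), where \(s=m_0\) or \(s=-m_0\).  Extend \(\xi\) to the
coefficients of all levels of \(\Psi\), and apply it to \eqref{eq:stream} and to
\(P[\Psi]=0\).  This gives \(\mathcal L(\xi\Psi)=Q(\xi\Psi)=0\).  Moreover, \(\xi\)
annihilates the finite levels.  Taking the part of \(\xi\Psi\) in one class and
using Lemma~\ref{lem:support}, we find that \((is,m_0,\delta_0)\) is
\(p_0\)-lowest for an element of \(\mathcal T\).

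\smallskip
\noindent\emph{Step 2: alternation between \(p_0\) and \(-p_0\).}
For \(j\geq0\), let \(p_j=(-1)^jp_0\), and let \(\kappa_j\) have
\(p_j\)-coordinates
\[
 \bigl(is,\ (-1)^jm_0,\ \delta_0+2jis\bigr).
\]
We show by induction that \(\kappa_j\) is \(p_j\)-lowest for some
\(\phi\in\mathcal T\).  Consider an exponent with \(p_j\)-coordinates
\((is+r_1,r_2,2jis+r_3)\), where \(r_1,r_2,r_3\) are real.  Taking imaginary
parts shows that
\begin{equation}\label{eq:ladder}
 r_1=0\ \text{ if it is harmonic},\qquad r_1=j+\tfrac12\ \text{ if it is viscous}.
\end{equation}
Suppose that the claim holds for \(j\).  By \eqref{eq:flip} and
\eqref{eq:ladder}, each characteristic exponent of \(\phi\) satisfies
\[
 h_{p_{j+1}}=h_{p_j}+2r_1\geq\delta_0,
\]
with equality at \(\kappa_j\).  By Lemma~\ref{lem:support}, \(\kappa_j\) is also
\(p_{j+1}\)-lowest for \(\phi\).  In \(p_{j+1}\)-coordinates it is the root \(-is\)
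on the level of \(\kappa_{j+1}\).  This level is independent by
Lemma~\ref{lem:independent}(b).  Lemma~\ref{lem:group} gives
\(is\notin\pm b+\Q\).  By \eqref{eq:ladder} for \(j+1\), the root \(is\) is not
congruent to another root modulo \(\Z\).  Lemma~\ref{lem:move} now completes the
induction.

\smallskip
\noindent\emph{Step 3: an irrational exponent.}
There are infinitely many even \(j>0\) for which
\[
 d=\sqrt{D_0+2jis}\notin\Q(i).
\]
Indeed, let \(n\) be a common denominator of \(D_0\) and \(s\).  If \(d\in\Q(i)\),
then \(nd=n_1+in_2\) is a Gaussian integer with \(n_1^2-n_2^2=n^2D_0\) and
\(n_1=O(\sqrt j)\).  This allows only \(O(\sqrt L)\) values \(j\leq L\).

Fix such a \(j\).  Then \(1,i,d,id\) are linearly independent over \(\Q\).  The
root \(\frac12+d\) of the level of \(\kappa_j\) is not congruent to any other
root.  It is not congruent to \(\pm b\) either, since
\((d+r)^2\notin\Q\) for \(r\in\Q\).  Lemma~\ref{lem:move} thus gives
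\(\phi\in\mathcal T\) whose exponents satisfy
\[
 k\in dp_0+\Q^2,\qquad\mu\in\Lambda(d+2jis)+\Q.
\]
Let \((a,m,\delta)\) be the \(q\)-coordinates of a \(q\)-lowest exponent of
\(\phi\).  Then
\begin{equation}\label{eq:m}
 a\in\Q+\Q d,\qquad m\in\Q+\frac{p_0\cdot q^\perp}{\abs q^2}\,d,\qquad
 \delta\in\Q+\Q d+\frac{2js\Lambda}{\abs q^2}\,i,
\end{equation}
and \(p_0\cdot q^\perp\ne0\).  For \(r\in\Q\), both \(m^2\) and \((a+r)^2+m^2\)
have a nonzero \(i\)-component in the basis \(1,i,d,id\).  Hence
\(b=\sqrt{1-m^2}\) is not rational, and \(a\notin\pm b+\Q\).  As
\(m\notin\Q(i)\), every level with first coordinate \(\pm m\) is admissible and
independent.  We also note that
\begin{equation}\label{eq:delta}
 \delta\notin\mathcal M:=\Q+\Q m+\Q\,im.
\end{equation}
Indeed, an element of \(\mathcal M\) with zero \(id\)-component lies in
\(\Q+\Q m\), and so has zero \(i\)-component.

\smallskip
\noindent\emph{Step 4: alternation between \(q\) and \(-q\).}
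For \(l\geq0\), let \(q_l=(-1)^lq\), and let \(\kappa'_l\) have
\(q_l\)-coordinates
\[
 \bigl(im,\ (-1)^lm,\ \delta+2lim\bigr).
\]
For rational \(r_1,r_2\) and any signs, the number
\((\pm im+r_1)^2+(\pm m+r_2)^2\) belongs to \(\mathcal M\), and it vanishes only
if \(r_1=r_2=0\).  Together with \eqref{eq:delta}, this has two consequences.
First, neither harmonic root of the level of \(\kappa'_l\) is congruent to
another root modulo \(\Q\).  Second, the characteristic exponents in the class
of \(\kappa'_l\) differ from \(\kappa'_l\) only in \(\mu\).  By the second
consequence and Lemma~\ref{lem:support}, if \(\kappa'_l\) is \(q_l\)-lowest for
\(\phi\in\mathcal T\), then
\begin{equation}\label{eq:cone}
 \supp\phi\subset\kappa'_l+\mathcal C.
\end{equation}
In that case \(\kappa'_l\) is also \(q_{l+1}\)-lowest, and by \eqref{eq:flip} it is
the root \(-im\) on the level of \(\kappa'_{l+1}\).  Starting from Step 3 and
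applying Lemma~\ref{lem:move} repeatedly, we conclude that every
\(\kappa'_l\) is lowest for an element of \(\mathcal T\) satisfying
\eqref{eq:cone}.

\smallskip
\noindent\emph{Step 5: the leading symbol of \(Q\).}
Use \(q\)-coordinates, and order each class lexicographically by
\((h_q,\Re m,\Re a)\).  Let \(\nu\) be the least exponent that occurs in a
coefficient of \(Q\).  Let \(t^n\) be the highest power of \(t\) that multiplies
\(\e_\nu\) there, and let \(c_\alpha\) be the coefficient of
\(t^n\e_\nu\partial^\alpha\) in \(Q\).  The polynomial
\[
 \ell(k,\mu)=\sum_{\alpha_1\leq3}c_\alpha(ik_1)^{\alpha_1}(ik_2)^{\alpha_2}(-\mu)^{\alpha_3}
\]
is nonzero and has degree at most three in \(k_1\).  If \(\kappa\) is the least
exponent of some \(\phi\in\mathcal T\), then \(\ell(\kappa)=0\).  This follows by
taking the terms of highest degree in \((x,t)\) in the coefficient of
\(\e_{\nu+\kappa}\) in \(Q\phi\).

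Consider the levels \(\gamma=(m,\delta+2lim)\) with \(l\) even.  At most one of
them has \(D\in\Q\).  Only \(O(\sqrt L)\) of those with \(l\leq L\) have
\(D=(b+r)^2\) with \(r\in\frac12+\Z\).  For the infinitely many others, the four
roots are pairwise incongruent modulo \(\Q\), and none lies in \(\pm b+\Z\).
Apply Lemma~\ref{lem:move} to each root \(a'\).  By \eqref{eq:cone}, \(\gamma\) is
the only level of least height of the resulting \(\phi'\).  The least exponent on
this level is a root in \(a'+\Q\), and so equals \(a'\).  Thus
\(\ell(a',\gamma)=0\) for all four roots.

As \(j\to\infty\) in Step 3, we have \(\abs{\Im d}\to\infty\), and \(m\) takes
infinitely many values by \eqref{eq:m}.  For each of them we have found
infinitely many levels.  These levels are therefore Zariski dense in
\(\CC^2\).  Divide \(\ell\) by \(\mathcal D\) as a polynomial in \(a\).  The
remainder has degree at most three and vanishes identically on each of these
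levels, so it is zero.  Hence \(\mathcal D\) divides \(\ell\).  This is impossible,
since \(\mathcal D\) has degree four in \(k_1\).
\end{proof}

\section{The analyticity radius: finiteness and linear growth}
\label{sec:radius}

\subsection{The lower bound at complex times}

We need the usual Gevrey estimate with the optimal slope and on complex discs
of fixed size.  Put \(\norm v_\rho=\sum_ke^{\rho\abs k}\abs{\widehat v(k)}\).

\begin{lemma}\label{lem:lower}
Let \(0<\sigma<\sqrt\Lambda\).  For all large \(T\), the solution extends
holomorphically to \(\abs{t-T}<4\), and there
\(\abs{\widehat u(t,k)}\leq e^{-\sigma T\abs k}\) for all \(k\).
\end{lemma}

\begin{proof}
Fix \(\sigma'\in(\sigma,\sqrt\Lambda)\).  For \(t\geq t_1\) and \(L\geq1\), set
\[
 Y(t)=\sum_k\min\bigl\{e^{\sigma'(t-t_1)\abs k},L\bigr\}\abs{\widehat u(t,k)}.
\]
The expansion gives \(\norm{u(t)}_0\leq Ce^{-\Lambda t}\), so the modes with
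\(\abs k^2<\Lambda\) contribute at most \(Ce^{-\Lambda t_1}\).  For the other
modes, \(\abs k^2-\sigma'\abs k\geq c_1\abs k^2\) with \(c_1>0\).  The weight is
submultiplicative in \(k\), and \(\sup_{\abs k\geq1}\abs ke^{-c_1s\abs k^2}\) is
integrable over \(s>0\).  Duhamel's formula therefore gives
\[
 Y(t)\leq Ce^{-\Lambda t_1}+C\sup_{t_1\leq s\leq t}Y(s)^2,
\]
with \(C\) independent of \(L\) and \(t_1\).  For large \(t_1\), a continuity
argument and the limit \(L\to\infty\) yield
\(\norm{u(t)}_{\sigma'(t-t_1)}\leq2Ce^{-\Lambda t_1}\).

The same bilinear estimate holds in the norm \(\norm\cdot_\rho\), uniformly in
\(\rho\), along rays of argument at most \(\pi/4\).  Take
\(\rho=\sigma'(T-10-t_1)\), with \(t_1\) fixed and large.  Picard iteration from
time \(T-10\) extends \(u\) holomorphically to the sector
\(\abs{\arg(t-T+10)}<\pi/4\), with \(\norm{u(t)}_\rho\leq1\).  This sector
contains the disc, and \(\rho\geq\sigma T\) for large \(T\).
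\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We shall use the following form of Harnack's inequality.  There is \(c_2>0\)
such that every subharmonic \(w\leq0\) on \(\abs t<4\) satisfies
\begin{equation}\label{eq:Harnack}
 \sup_{\abs t\leq2}w(t)\leq c_2\int_0^1w(s)\,ds.
\end{equation}
By the Riesz decomposition, it is enough to check this for harmonic functions,
where it is classical, and for \(w=-\mathcal G(\cdot,z)\), where \(\mathcal G\) is the
Green function of the disc.  In that case it follows from
\(\int_0^1\mathcal G(s,z)\,ds\leq C(4-\abs z)\leq C'\mathcal G(t,z)\) for \(\abs t\leq2\).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The solution is holomorphic, with values in \(L^2\), on a connected complex
neighborhood \(\Omega\) of \((0,\infty)\); see \cite[Chapter 12]{CF}.  The
functions
\[
 w_k(t)=\abs k^{-1}\log\abs{\widehat u(t,k)},\qquad k\ne0,
\]
are thus subharmonic and locally uniformly bounded above.  By
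\eqref{eq:radius}, \(\limsup_kw_k(t)=-\rad(u(t))\).

\smallskip
\noindent\emph{The growth rate.}
Lemma~\ref{lem:lower} gives \(\liminf\rad(u(t))/t\geq\sqrt\Lambda\).  It remains to
prove \eqref{eq:in-measure}, which also gives equality.  Suppose that, along a
sequence \(T\to\infty\), the set in \eqref{eq:in-measure} has measure at least
\(\eta>0\).  Choose numbers
\[
 0<\sigma<\sqrt\Lambda<\sigma_1<\sigma_2<\sigma_3<\sigma+c_2\eta\varepsilon.
\]
By Lemma~\ref{lem:lower}, \(w_k+\sigma T\leq0\) on \(\abs{t-T}<4\).  Fatou's lemma
and \eqref{eq:Harnack} give
\[
 \limsup_{\abs k\to\infty}\ \sup_{\abs{t-T}\leq2}w_k(t)\leq-(\sigma+c_2\eta\varepsilon)T.
\]
Hence \(\psi\) is holomorphic in a neighborhood of
\(\{\abs{\Im x}\leq\sigma_3T,\ \abs{t-T}\leq1\}\).

By Theorem~\ref{thm:trans}, there is a real point \(x_0\), depending on \(T\),
with \(\abs{P_*[\psi](x_0,T)}\geq e^{-CT}\).  Apply Theorem~\ref{thm:jet} at
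\((x_0,T)\), with \(R=\sigma_3T\) and \(r=\sigma_2/\sigma_3\).  We obtain
\[
 \abs{u(T,x)}\leq e^{C_1T}\qquad(x\in\CC^2,\ \abs{x-x_0}\leq\sigma_2T),
\]
where \(C_1\) does not depend on \(T\).  By periodicity, this bound holds on the
whole tube \(\abs{\Im x}\leq\sigma_1T\) once \(T\) is large.  Consequently,
\[
 \abs{\widehat u(T,k)}\leq e^{(C_1-\sigma_1\abs k)T}\qquad\text{for all }k.
\]
On the other hand, if \((k,\mu)\in\supp\Psi\), then
\(\liminf_{t\to\infty}e^{\mu t}\abs{\widehat u(t,k)}>0\).  It follows that
\(\mu\geq\sigma_1\abs k-C_1\) on \(\supp\Psi\).  Along the infinite level of
Lemma~\ref{lem:infinite}, however,
\[
 \mu=\Lambda a+O(1),\qquad\abs k=\sqrt\Lambda\,a+O(1),\qquad a\to\infty.
\]
This contradicts \(\sigma_1>\sqrt\Lambda\) and proves (b).

\smallskip
\noindent\emph{Finiteness.}
Let \(w=\limsup_kw_k\) on \(\Omega\).  Its upper semicontinuous regularization
\(w^*\) is subharmonic and agrees with \(w\) outside a polar set
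\cite[Theorem 3.4.3]{Ran}.  By (b), \(w\) is finite at some times, so
\(w^*\not\equiv-\infty\).  Since \(\Omega\) is connected, the set where
\(w^*=-\infty\) is polar \cite[Theorem 3.5.1]{Ran}.  This proves (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trig}]
For every \(\rho\), local existence in the norm \(\norm\cdot_\rho\) gives
\(\rad(u(t))\geq\rho\) for small \(t\).  Thus \(\rad(u(t))\to\infty\) as \(t\to0\).
Choose a small \(t_2\) outside the polar set of Theorem~\ref{thm:main}(a), and
then a sufficiently small \(t_1\) outside that set.
\end{proof}

\section{Discussion and open problems}
\label{sec:scope}

Theorem~\ref{thm:main} concerns the unforced equations on the square torus.
Of its two ingredients, Theorem~\ref{thm:jet} is local and applies to planar
flows in any domain.  Theorem~\ref{thm:trans} uses the large-time expansion,
the reality of \(u\), and the rationality of the frequencies.  The argument is
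not effective: \(P_*\) is obtained by counting, and we give no explicit upper
bound for the radius at a prescribed time.

We close with two questions.

\smallskip
\noindent{\it Exceptional times.}
We do not know whether the polar set in Theorem~\ref{thm:main}(a) is always
empty, or whether \(\rad(u(t))/t\) converges without any exceptional set.
Estimate \eqref{eq:Schottky} needs a disc of complex times, and entire
analyticity at a single instant does not supply one.

\smallskip
\noindent{\it Three dimensions.}
On \(\T^3\), the entire solutions include Beltrami flows and the flows in which
a third velocity component is transported passively by an elementary planar
flow.  A classification would require a three-dimensional version of the count
in Proposition~\ref{prop:P}.  It would also require a replacement for
Theorem~\ref{thm:trans} that allows for the intermediate invariant classes,
such as planar flows.

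\end{document}
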